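\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\BB}{\mathcal B}
\newcommand{\uz}{\mathsf 0}
\newcommand{\uo}{\mathsf 1}
\newcommand{\dz}{\bar{\mathsf 0}}
\newcommand{\dn}{\bar{\mathsf 1}}
\newcommand{\lend}{{\vdash}}
\newcommand{\rend}{{\dashv}}
\DeclareMathOperator{\enc}{enc}
\DeclareMathOperator{\val}{val}

\title{Undecidability of Reachability for String Rewriting\\ with Two Rules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that reachability is undecidable for string rewriting systems
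with two rules. The previous bound, due to Matiyasevich and
S\'enizergues, was three rules. The new bound is optimal, since
reachability is decidable for one rule. The result holds for a fixed
system over two letters, one of whose rules is $aabb\to\eps$. For this
system, the descendants of a fixed word form a complete recursively
enumerable set, and so do the words that rewrite to the empty word.
The proof shows that
(a)~the rule $aabb\to\eps$ implements any finite table of cancellations
between opening and closing brackets,
(b)~with such a table, repeated insertion of one word simulates a
cellular automaton, and
(c)~the inserted word can also erase the record of elapsed time that
this simulation leaves behind.
\end{abstract}

\section{Introduction}

\noindent
The reachability problem asks whether one given term or word can be
rewritten into another. It is the most basic decision problem about a
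rewrite system, and algorithms for other properties are often built
around it. For instance, Bargu\~n\'o, Godoy, Huntingford and
Tiwari~\cite{BGHT} decide termination of right-shallow right-linear term
rewrite systems (TRS) by studying the terms reachable from constants and
from flat terms.

A string rewriting system (SRS) is a TRS over unary symbols, so all its
rules are linear. Even a very short string rule can perform a small
computation. Under the rule $aabb\to\eps$, the words
\[
aa\cdot bb,\qquad aa\cdot abbabb,\qquad aabaab\cdot bb
\]
all rewrite to the empty word, whereas $aabaab\cdot abbabb$ is
irreducible. Thus the rule reads one bit on each side, and erases both
unless both are set.

Reachability for SRS is undecidable in general~\cite{Post,Markov}, and
there are two usual ways to look for decidable cases. One is to restrict
the shape of the rules. Reachability is decidable for right-shallow
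right-linear TRS, and for the larger class of right-linear finite path
overlapping TRS~\cite{TKS}. The other is to restrict the number of
rules. For one string rule the problem is easily decidable. On the
negative side, Tseytin found a semigroup with seven defining relations
and undecidable word problem (see~\cite{NB}), and
Matiyasevich~\cite{Mat} found one with three relations, that is, six
rewrite rules. In 1996, Matiyasevich and S\'enizergues~\cite{MS} proved
that reachability, which they call accessibility, is undecidable for
three rules. This left the case of two rules. The exact boundary is
still asked for in Kfoury's recent list~\cite[Open Problem~13]{Kfoury}.

We determine this boundary. We construct a word $R\in\{a,b\}^*$ such
that reachability is undecidable for the system
\begin{equation}\label{eq-system}
S_R=\{\;aabb\to\eps,\quad (aab)^2a^4(abb)^4b^2\to R\;\}.
\end{equation}
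As a term rule, the first rule is $a(a(b(b(x))))\to x$, which belongs to
the decidable class of~\cite{BGHT}. So a single linear rule outside that
class is enough for undecidability.

The argument has three parts.
\\(1)
In Section~\ref{sec-brackets}, we introduce bracket systems, which may
have many rules but only one nonempty right-hand side. We encode each of
them by a system of the form~\eqref{eq-system}.
\\(2)
In Section~\ref{sec-automaton}, we simulate a cellular automaton by a
bracket system. Since the same word is inserted every time, the state of
a cell is stored in the moment of its insertion.
\\(3)
In Section~\ref{sec-undec}, we remove the remaining obstacle: the words
produced in~(2) reveal the running time, so a target word would bound
the search. We then prove that reachability for $S_R$ is undecidable,
even from a fixed source word, and also with the empty word as target.

The division of work between one long rule that holds a program and
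short rules that decode it goes back to Matiyasevich~\cite{Mat}, and is
also used in~\cite{MS}. Neary's binary tag systems~\cite{Neary} obtain
different behaviours from one long word by reading it with different
shifts, and part~(2) is in the same spirit. The rules used there replace
an opening and a closing bracket by closing brackets followed by opening
ones, and so have the shape of Dehornoy's subword
reversing~\cite{Dehornoy}. Our proofs do not use results from these
papers.

\section{Preliminaries}\label{sec-prelim}

\noindent
Our terminology for string rewriting follows~\cite{BookOtto}. The empty
word is $\eps$, and $|w|$ is the length of $w$. A word $v$ is a
\emph{factor} of $w$ if $w=uvu'$ for some words $u,u'$. An SRS $S$ is a
set of rules $l\to r$, where $l$ and $r$ are words over a finite
alphabet. We write $ulu'\to_S uru'$ if $l\to r$ is in $S$, and
$\to_S^*$ for the reflexive-transitive closure of this relation. If
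$w\to_S^*t$, then $t$ is \emph{reachable} from $w$, or a
\emph{descendant} of $w$.

A recursively enumerable (r.e.) set is \emph{complete} if every r.e.\
set is many-one reducible to it. Complete sets exist and are
undecidable. For a finite SRS, the descendants of a word form an r.e.\
set, and so do the words from which it is reachable.

The following observation is folklore.

\begin{lemma}\label{lem-one}
Reachability is decidable for SRS with one rule.
\end{lemma}
\begin{proof}
All steps change the length by the same amount. Hence the words in a
derivation from $w$ to $t$ have length at most $\max(|w|,|t|)$, and a
finite search suffices.
\end{proof}

\section{Bracket Systems and Their Encoding by Two Rules}\label{sec-brackets}

\noindent
We first introduce a class of systems that is easier to program
than~\eqref{eq-system}, and show that it suffices to work in this class.

\begin{defi}
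A \emph{bracket table} consists of disjoint finite alphabets $\XX$ and
$\YY$ of \emph{opening} and \emph{closing} letters, a set
$C\subseteq\XX\times\YY$, and subsets $I\subseteq\XX$ and
$J\subseteq\YY$. We put
\[
E=C\cap(I\times J).
\]
Together with a set $\BB$ of words over $\XX\cup\YY$, the table defines
the rules
\[
\begin{array}{lll}
XY\to\eps & \text{for }(X,Y)\in C & \text{(\emph{cancellations})},\\
XY\to r & \text{for }(X,Y)\in E\text{ and }r\in\BB & \text{(\emph{births})}.
\end{array}
\]
Their rewrite relation is written $\to_\BB$. A word is \emph{final} if
it lies in $\YY^*\XX^*$. The set of final words reachable from $w$ is
written $N_\BB(w)$. If $\BB=\{\rho\}$, we call the set of rules a
\emph{bracket system} and write $\to_\rho$ and $N_\rho$.
\end{defi}

Only bracket systems will be encoded by two rules. Larger sets $\BB$,
possibly infinite, serve to analyse them. We omit the subscript $\BB$
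when it is clear. Note that final words are irreducible.

\begin{lemma}\label{lem-order}
Let $u,u',w$ be words, $X\in\XX$ and $Y\in\YY$.
\begin{enumerate}[\rm(i)]
\item The set $N(uXYu')$ is empty if $(X,Y)\notin C$, equals $N(uu')$ if
$(X,Y)\in C\setminus E$, and equals
$N(uu')\cup\bigcup_{r\in\BB}N(uru')$ if $(X,Y)\in E$.
\item $N(uwu')=\bigcup_{v\in N(w)}N(uvu')$.
\end{enumerate}
\end{lemma}
\begin{proof}
An opening letter can only be rewritten together with its right
neighbour, and a closing letter together with its left neighbour. Hence
a derivation from $uXYu'$ to a final word contains a step that rewrites
the displayed factor $XY$, and all earlier steps take place to its left
or to its right. This step can be moved to the front without changing
the length of the derivation. This proves~(i).

In~(ii), the inclusion $\supseteq$ is clear. For the other one, we use
induction on the length of a derivation from $uwu'$ to a final word. If
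$w$ is final, take $v=w$. Otherwise $w$ has a factor $XY$. We move the
step that rewrites it to the front, and apply the induction hypothesis
to the rest of the derivation.
\end{proof}

We write $w\approx w'$ if $N(w)=N(w')$. By Lemma~\ref{lem-order}(ii),
$w\approx w'$ implies $uwu'\approx uw'u'$. If $t$ is final, then
$w\approx t$ says that $t$ is reachable from $w$ and that no other final
word is.

The next lemma bounds the effect of a word $\rho$ inside which further
births can take place.

\begin{lemma}\label{lem-invariant}
If $N_\BB(\rho)\subseteq\BB$, then $N_\rho(w)\subseteq N_\BB(w)$ for
every word $w$.
\end{lemma}
\begin{proof}
We use induction on the length of a derivation $w\to_\rho^*t$ with $t$
final. Length $0$ is trivial. Otherwise let $w\to_\rho w'$ be the first
step, so that $t\in N_\BB(w')$ by induction. If this step is a
cancellation, then $w\to_\BB w'$ and we are done. If it is a birth
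$uXYu'\to_\rho u\rho u'$, then Lemma~\ref{lem-order}(ii) gives
$r\in N_\BB(\rho)\subseteq\BB$ with $t\in N_\BB(uru')$, and
$w\to_\BB uru'$.
\end{proof}

We now turn to the encoding. Define the \emph{opening bits} $\uz,\uo$
and the \emph{closing bits} $\dz,\dn$ to be the words
\[
\uz=aa,\qquad \uo=aabaab,\qquad \dz=bb,\qquad \dn=abbabb.
\]
A \emph{bit word} is a product of bits. Its factorization into bits is
unique. Indeed, no bit begins with $ba$, so the first bit is $\uo$ if
the word begins with $aaba$, and it is determined by the first two
letters otherwise. The second left-hand side in~\eqref{eq-system} is the
bit word
\[
L=\uo\,\uz\,\uz\,\dn\,\dn\,\dz .
\]

\begin{lemma}\label{lem-bits}
Let $R$ be a bit word. The $S_R$-steps from a bit word are exactly the
applications of the following rules to its sequence of bits:
\[
\uz\,\dz\to\eps,\qquad \uo\,\dz\to\uz\,\dz,\qquad
\uz\,\dn\to\uz\,\dz,\qquad \uo\,\uz\,\uz\,\dn\,\dn\,\dz\to R.
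\]
\end{lemma}
\begin{proof}
Consider an occurrence of $aabb$ in a bit word, and locate its middle
factor $ab$. This is not the first $ab$ of a bit $\uo$, which is
followed by $a$, nor the second $ab$ of a bit $\dn$, which is preceded
by $b$. Three cases remain.
\begin{enumerate}[(a)]
\item It lies across the boundary of two bits. These are then
$\uz\,\dz$, and the step deletes them.
\item It is the second $ab$ of a bit $\uo$. The next bit begins with
$b$, so it is $\dz$. The step turns $\uo\,\dz$ into $aabb=\uz\,\dz$.
\item It is the first $ab$ of a bit $\dn$. The previous bit ends with
$a$, so it is $\uz$. The step turns $\uz\,\dn$ into $aabb=\uz\,\dz$.
\end{enumerate}
Now consider an occurrence of
$L=(aab)^2a^3\cdot aabb\cdot(abb)^3b^2$, and apply this analysis to the
displayed factor $aabb$. Case~(b) is impossible because the next letter
is $a$. Case~(a) is impossible because no bit word begins with
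$(abb)^3b$. So we are in case~(c). The bit word to the left of
$\uz\,\dn$ ends with $aabaab\,aa$, and hence with the bits $\uo\,\uz$.
The bit word to the right begins with $abbabb\,bb$, and hence with the
bits $\dn\,\dz$.
\end{proof}

\begin{thm}\label{thm-encoding}
For every bracket system, with word $\rho$, one can construct a morphism
$\enc:(\XX\cup\YY)^*\to\{a,b\}^*$ with the following property. If
$R=\enc(\rho)$, then for every word $w$ and every final word $t$,
\[
w\to_\rho^*t\quad\Longleftrightarrow\quad \enc(w)\to_{S_R}^*\enc(t).
\]
\end{thm}
\begin{proof}
After adding unused letters, we can write $\XX=\{X^1,\dots,X^d\}$ and
$\YY=\{Y^1,\dots,Y^d\}$. With $X\in\XX$ and $Y\in\YY$ we associate
binary strings of length $2d+3$:
\[
\begin{array}{ccccccccccc}
\xi(X)&=&p_1&q_1&\cdots&p_d&q_d&0&0&f,\\
\eta(Y)&=&p'_1&0&\cdots&p'_d&0&f'&f'&0.
\end{array}
\]
Here $p_k=1$ iff $(X,Y^k)\notin C$, $\;q_k=1$ iff $X=X^k$, $\;p'_k=1$
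iff $Y=Y^k$, $\;f=1$ iff $X\in I$, and $f'=1$ iff $Y\in J$. Let
$\enc(X)$ be $\xi(X)$ written backwards in opening bits, and let
$\enc(Y)$ be $\eta(Y)$ written forwards in closing bits. The morphism
$\enc$ is injective.

On $\enc(XY)$, the first three rules of Lemma~\ref{lem-bits} remove the
entries of $\xi(X)$ and $\eta(Y)$ in pairs, starting with the first
entries. They stop only at a position where both entries are $1$. Such a
position exists iff $(X,Y)\notin C$, and it is then among the first
$2d$ positions.

$\Rightarrow$: If $(X,Y)\in C$, then $\enc(XY)\to^*\eps$. If
$(X,Y)\in E$, then removing the first $2d$ pairs leaves $L$, which
rewrites to $\enc(\rho)$. So every step is simulated.

$\Leftarrow$: A \emph{remnant} of $XY$ is a nonempty word obtained from
$\enc(XY)$ by zero or more steps with the first three rules. It consists
of $k\geq1$ opening bits followed by $k$ closing bits. These are the
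last $k$ entries of $\xi(X)$ and $\eta(Y)$, except that one of the two
innermost bits may have been changed from $1$ to $0$. A bit word
\emph{represents} $w'$ if it is obtained from $\enc(w')$ by replacing
the encoding of each factor $XY$ of $w'$ by a remnant of $XY$. Note that
these factors are pairwise disjoint.

We claim that every descendant of $\enc(w)$ represents a descendant of
$w$. Consider a step from a word that represents $w'$. Each left-hand
side in Lemma~\ref{lem-bits} contains an opening bit followed by a
closing bit. These must be the innermost bits of the remnant of some
factor $XY$.
\begin{enumerate}[$\bullet$]
\item Suppose that the step uses one of the first three rules. If the
remnant does not disappear, the result still represents $w'$. If it
does, then $(X,Y)\in C$, and the result represents $w'$ with $XY$
cancelled.
\item Suppose that the step uses $L\to R$. The closing bits then begin
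with $\dn\,\dn$. The string $\eta(Y)$ ends with $0$, and it can have two
consecutive ones only at $f'f'$. Hence $k=3$, the remnant is exactly the
occurrence of $L$, and $f=f'=1$. The first $2d$ pairs have been removed,
so $(X,Y)\in C$. Therefore $(X,Y)\in E$, and the result represents $w'$
with $XY$ replaced by $\rho$.
\end{enumerate}
This proves the claim. Suppose now that $\enc(t)$ represents $w'$. In
$\enc(t)$ no opening bit is followed by a closing bit. So $w'$ is final
and $\enc(w')=\enc(t)$, which gives $w'=t$.
\end{proof}

\section{Simulation of a Cellular Automaton}\label{sec-automaton}

\noindent
Throughout this section we fix a finite alphabet $\Gamma$, a map
$F:\Gamma^3\to\Gamma$, and a set of two-letter words over $\Gamma$,
called \emph{links}. We assume that the two letters of a link are
different.

A \emph{triple} is a word $w=\alpha\beta\gamma$ such that $\alpha\beta$
and $\beta\gamma$ are links. These are its \emph{left} and \emph{right}
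links. They are different from each other, and together they determine
$w$. The \emph{value} of $w$ is $\val(w)=F(w)$. We also fix finitely
many further objects, called \emph{seeds}, each with a value in
$\Gamma$. Triples and seeds are called \emph{cells}.

A sequence of cells $z=u_1\cdots u_m$ \emph{spells} the word
$\val(u_1)\cdots\val(u_m)$. It is \emph{linked} if all two-letter
factors of this word are links. In that case, the \emph{successor} $z'$
of $z$ is the sequence of three-letter factors of this word, from left
to right. Thus $z'$ consists of $m-2$ triples, and is empty if $m\leq2$.
It spells the result of one step of the cellular automaton with local
rule $F$. We call $z$ a \emph{population} if $z,z',z'',\dots$ are all
linked. The empty sequence is a population.

Before defining the table, we describe the idea. We use letters
$X_0,\dots,X_n$ and $Y_0,\dots,Y_n$, and for $0\leq i\leq n$ the words
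\[
x_i=X_nX_{n-1}\cdots X_{i+1},\qquad
y_i=Y_{i+1}\cdots Y_{n-1}Y_n,\qquad V_i=y_ix_i.
\]
In particular $x_n=y_n=\eps$. Think of $V_i$ as an individual of age
$i$. Neighbouring individuals grow older by cancelling against each
other, and they disappear at age $n$. When two neighbours reach a pair
of ages in $E$, a new individual $V_0$ is born between them. We will
regard cells and links as small numbers, and use a large unit of time
$D$. A cell $u$ of one generation is born at time $u$. The link $g$
between two such cells is born at time $4D+g$. After the cells have
died, the triple $w$ between two links is born at time $13D+w$, and
belongs to the next generation.

Formally, assign distinct powers of $4$ to all cells and links, and
identify each of them with its number. Uniqueness of base-$4$ expansions
gives the following property.
\begin{equation}\label{eq-sums}
\text{Two equal sums of at most three cells and links have the same summands.}
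\end{equation}
Let $D$ be ten times the largest of these numbers, and let $n=10D$. An
integer is \emph{near} $kD$ if it differs from $kD$ by at most $D/4$.

We write a pair $(X_i,Y_j)$ as the point $(i,j)$, and call $i-j$ its
\emph{offset}. The \emph{segment} with start $(i,j)$ and end $(i+k,j+k)$
is the set $\{(i+t,j+t)\mid 1\leq t\leq k\}$. It contains its end but
not its start, and all its points have the same offset. We use the
segments in the following table. Types 1--3 are present for every linked
pair of cells $uv$, with $g=\val(u)\val(v)$. Types 4--6 are present for
every triple $w$, with left link $g$ and right link $h$.
\[
\begin{array}{c|l|l|l}
\text{type}&\text{start}&\text{end}&\text{offset}\\\hline
1&(D-u,\;D-v)&(4D+g-u,\;4D+g-v)&v-u\\
2&(4D+g-u,\;0)&(n,\;6D+u-g)&\text{near }4D\\
3&(0,\;4D+g-v)&(6D+v-g,\;n)&\text{near }{-4D}\\\hline
4&(6D-g,\;6D-h)&(9D+w-g,\;9D+w-h)&h-g\\
5&(9D+w-g,\;0)&(n,\;D+g-w)&\text{near }9D\\
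6&(0,\;9D+w-h)&(D+h-w,\;n)&\text{near }{-9D}
\end{array}
\]
The set $C\subseteq\{0,\dots,n\}^2$ consists of
\begin{enumerate}[$\bullet$]
\item all points of these segments,
\item all points with offset near $3D$ or near $-D$, and
\item all points with a coordinate equal to $0$.
\end{enumerate}
By the last item, $X_0$ cancels every closing letter and $Y_0$ cancels
every opening letter. The sets $I$ and $J$ consist of the first and of
the second coordinates, respectively, of the ends of the segments of
types 1 and~4. This completes the bracket table.

We cannot choose $E$ freely, since it must equal $C\cap(I\times J)$. The
first lemma shows that no unintended births arise.

\begin{lemma}\label{lem-table}\leavevmode
\begin{enumerate}[\rm(i)]
\item The segments of types 1 and 4 have pairwise different offsets, and
$E$ is the set of their ends.
\item If $(i,j)\in E$, then $(i+1,j+1)\notin C$, and
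$(i+1,\,3D-u+1)\notin C$ for every cell $u$.
\item If a pair of cells $uv$ is not linked, then
$(3D-u+1,\,3D-v+1)\notin C$.
\end{enumerate}
\end{lemma}
\begin{proof}
A point of $C$ with positive coordinates has offset near $0$, $\pm4D$,
$\pm9D$, $3D$ or $-D$. If the offset is near $0$, the point lies on a
segment of type 1 or~4. The offset of such a segment is $v-u$ with
$u\neq v$, or $h-g$ with $g\neq h$. By~\eqref{eq-sums}, it is not the
difference of any other ordered pair of cells or links. This
proves~(iii) and the first claim of~(i).

The ends of these segments are in $E$ by definition. Conversely, let
$(i,j)\in E$. Each of $i,j$ is within $D/10$ of $4D$ or of $9D$, so the
offset is near $0$ or $\pm5D$. As $(i,j)\in C$, it is near $0$, and
there are two cases.
\begin{enumerate}[$\bullet$]
\item Both coordinates are near $4D$. The point then lies on a segment
of type~1, say for the pair $uv$. We have $i=4D+g_1-u_1$, where the link
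$g_1$ begins with $\val(u_1)$, and $j=4D+g_2-v_2$, where the link $g_2$
ends with $\val(v_2)$. From $i-j=v-u$ we get
\[
g_1+v_2+u=g_2+u_1+v.
\]
By~\eqref{eq-sums} and $u\neq v$, we have $g_1=g_2$, $u_1=u$ and
$v_2=v$. So $g_1=\val(u)\val(v)$, and $(i,j)$ is the end of the segment.
\item Both coordinates are near $9D$. The point then lies on a segment
of type~4, say for the triple $w$ with links $g,h$. We have
$i=9D+w_1-g_1$ and $j=9D+w_2-h_2$, where $g_1$ is the left link of $w_1$
and $h_2$ is the right link of $w_2$. From $i-j=h-g$ we get
\[
w_1+h_2+g=w_2+g_1+h.
\]
By~\eqref{eq-sums} and $g\neq h$, we have $w_1=w_2$, $g_1=g$ and
$h_2=h$. So $w_1=w$, and again $(i,j)$ is the end of the segment.
\end{enumerate}
This proves~(i). For~(ii), the point $(i+1,j+1)$ lies beyond the end of
the only segment with its offset. The point $(i+1,3D-u+1)$ has offset
near $D$ or near $6D$. Hence neither is in $C$.
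\end{proof}

The simulation itself only needs births of $V_0$. In
Section~\ref{sec-undec}, however, a birth will be able to produce other
words as well, so we allow for them now.

\begin{defi}
A set $\BB$ of final words is \emph{tame} if it contains $V_0$ and each
of its other members begins with $Y_{3D-u+1}$ for some cell $u$.
\end{defi}

\begin{lemma}\label{lem-collisions}
Let $\BB$ be tame.
\begin{enumerate}[\rm(i)]
\item If $uv$ is a linked pair of cells, $g=\val(u)\val(v)$ and
$D\leq k\leq 3D$, then
\[
x_{k-u}\,y_{k-v}\;\approx\;x_{3D-u}\,y_{3D-v}\;\approx\;
y_{6D+u-g}\,x_{6D+v-g}.
\]
\item If $w$ is a triple with links $g,h$, and $u$ is any cell, then
\[
x_{6D+u-g}\,y_{6D+u-h}\;\approx\;y_{D+g-w}\,x_{D+h-w}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For $i,j\geq1$ we have $x_{i-1}y_{j-1}=x_i\,X_iY_j\,y_j$. If
$(i,j)\in C\setminus E$, then Lemma~\ref{lem-order}(i) gives
$x_{i-1}y_{j-1}\approx x_iy_j$. Let $(i,j)\in E$. Then $i,j<n$. By
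Lemmas~\ref{lem-table}(ii) and~\ref{lem-order}(i), no final word is
reachable from $x_iy_j$, or from $x_i\,r\,y_j$ with
$r\in\BB\setminus\{V_0\}$. Hence
\[
x_{i-1}y_{j-1}\;\approx\;x_iy_0\cdot x_0y_j .
\]
To prove~(i), we follow the segment of type~1 for $uv$. By
Lemma~\ref{lem-table}(i), its only point in $E$ is its end. So we pass
through $x_{3D-u}y_{3D-v}$ and arrive at
$x_{4D+g-u}y_0\cdot x_0y_{4D+g-v}$. The segments of types 2 and 3
contain no point of $E$. Following them turns the two factors into
$y_{6D+u-g}$ and $x_{6D+v-g}$. The proof of~(ii) is the same, with the
segments of types 4, 5 and~6 for $w$.
\end{proof}

We represent a sequence of cells $z=u_1\cdots u_m$ by its state at time
$3D$, that is, by the word
\[
V(z)=V_{3D-u_1}\cdots V_{3D-u_m}.
\]
The next lemma shows that cancelling $13D$ letters on each side advances
a population by one generation. It also shows that an extra individual
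$V_0$ at the right end does no harm.

\begin{lemma}\label{lem-round}
From a population $z=u_1\cdots u_m$ one can compute final words
$\varphi(z)$ and $\psi(z)$ such that the following hold for every tame
$\BB$.
\begin{enumerate}[\rm(i)]
\item $V(z)\approx\varphi(z)$ and $\varphi(z)V_0\approx\psi(z)$.
\item $X_0^{13D}\,\psi(z)\,Y_0^{13D}\approx\varphi(z')$.
\item If $m=0$, then $\varphi(z)=\eps$ and $\psi(z)=V_0$. If $m\geq1$,
then both words begin with $Y_{3D-u_1+1}$, and $\varphi(z)$ ends with
$X_{3D-u_m+1}$ and contains exactly $m$ occurrences of $Y_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
We define $\varphi(z)$ by induction on $m$. For $m\leq1$, let
$\varphi(z)=V(z)$. For $m\geq2$, put $g_k=\val(u_k)\val(u_{k+1})$.
Applying Lemma~\ref{lem-collisions}(i) between neighbouring cells gives
\[
V(z)\;\approx\;y_{3D-u_1}\,
\prod_{k=1}^{m-1}\bigl(y_{6D+u_k-g_k}\,x_{6D+u_{k+1}-g_k}\bigr)\;x_{3D-u_m}.
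\]
If $m=2$, the right-hand side is final, and we take it as $\varphi(z)$.
It has $11D+g_1$ letters of each kind.

If $m\geq3$, write $z'=w_2\cdots w_{m-1}$, where $w_k$ has the links
$g_{k-1},g_k$. By Lemma~\ref{lem-collisions}(ii),
\[
V(z)\;\approx\;y_{3D-u_1}\,y_{6D+u_1-g_1}
\prod_{k=2}^{m-1}\bigl(y_{D+g_{k-1}-w_k}\,x_{D+g_k-w_k}\bigr)\;
x_{6D+u_m-g_{m-1}}\,x_{3D-u_m}.
\]
Since $z'$ is linked, Lemma~\ref{lem-collisions}(i) lets us replace each
inner factor $x_{D+g_k-w_k}y_{D+g_k-w_{k+1}}$ by
$x_{3D-w_k}y_{3D-w_{k+1}}$. The result has the form $P\,V(z')\,Q$. Here
$P$ is $y_{3D-u_1}y_{6D+u_1-g_1}$ followed by the first $2D-g_1$ letters
of $y_{D+g_1-w_2}$. So $P$ contains $Y_n$ exactly twice, and
\[
|P|=(7D+u_1)+(4D-u_1+g_1)+(2D-g_1)=13D.
\]
Symmetrically, $Q$ consists of $13D$ opening letters. We put
$\varphi(z)=P\,\varphi(z')\,Q$. The claims about $\varphi$ in~(i)
and~(iii) follow by induction.

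Next we define $\psi(z)$. For $m=0$ it is $V_0$. For $m\geq1$ we have
$x_{3D-u_m}\,y_0\approx y_{7D+u_m}$, because all the pairs that meet
have offset near $3D$, and so lie in $C\setminus E$. If $m=1$, we
therefore take $\psi(z)=y_{3D-u_1}y_{7D+u_1}x_0$, which has $n$ letters
of each kind. If $m\geq2$, then $\varphi(z)$ ends with
$x_{6D+u_m-g_{m-1}}\,x_{3D-u_m}$, and
\[
x_{6D+u_m-g_{m-1}}\,y_{7D+u_m}\;\approx\;x_{9D-g_{m-1}}
\]
because the offset is now near $-D$. Thus $y_0$ cancels the last $n$
letters of $\varphi(z)$. We let $\psi(z)$ be $\varphi(z)$ with these
letters replaced by $x_0$. This completes (i) and~(iii).

It remains to prove~(ii). If $m\leq2$, then $\psi(z)$ has equally many
closing and opening letters, fewer than $13D$ of each. So everything
cancels, and indeed $\varphi(z')=\eps$. If $m\geq3$, then
$\psi(z)=P\,\varphi(z')\,Q'$, where $Q'$ consists of $13D$ opening
letters, and the context cancels exactly $P$ and $Q'$.
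\end{proof}

\section{Undecidability of Reachability for Two-Rule SRS}\label{sec-undec}

\noindent
The simulation alone does not make reachability undecidable. A
population shrinks in each generation. More seriously, each generation
leaves behind the words $P$ and $Q$ of the last proof, so the length of
a target word bounds the number of generations.

We solve both problems by choosing a richer word $\rho$ than $V_0$. It
contains a birth redex enclosed in $X_0^{13D}$ and $Y_0^{13D}$. Using
this redex repeatedly builds arbitrarily many nested layers. A
computation starts in the innermost layer. Each layer advances it by one
generation, erases the words $P$ and $Q$, and may add new cells at the
two ends. Of course, the same word $\rho$ is inserted at every birth of
the simulation, where a nested computation is not wanted. There it does
no harm: if it leaves anything behind, its first letter does not cancel
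against the left parent, and no final word can be reached. This is the
purpose of tameness.

We first choose the cellular automaton. Let $H\subseteq\mathbb N$ be an
r.e.\ set. Take a deterministic Turing machine with tape squares
$0,1,2,\dots$ that starts on square $0$ of the blank tape, runs forever
and never leaves the tape. It enumerates $H$, producing each element
infinitely often. Whenever it produces $e$, it moves its data to the
right of square $e+1$, blanks the squares $0,\dots,e+1$, and writes a
special symbol $\#$ on square $e$. It then spends at least two
consecutive moments to the right of square $e+1$, erases the $\#$, and
resumes the enumeration. It makes no other use of $\#$.

We describe the run by infinite words $c_0,c_1,\dots$ with positions
$-1,0,1,\dots$. In $c_t$,
\begin{enumerate}[$\bullet$]
\item position $-1$ holds the letter $\lend$;
\item a position $k$ with $0\leq k<t$ holds a \emph{square letter},
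which records the content of square $k$ after $t-1$ steps, the state if
the head is on it, the parity of $k$, a flag \emph{first} if $k=0$, and
a flag \emph{last} if $k=t-1$;
\item a position $k\geq t$ holds $\rend_0$ or $\rend_1$, according to
the parity of $k$.
\end{enumerate}
Thus $c_0=\lend\,\rend_0\,\rend_1\,\rend_0\cdots$. We write $c_t[i,j]$
for the factor at positions $i,\dots,j$.

Let $\Gamma$ consist of $\lend,\rend_0,\rend_1$ and all possible square
letters. Every letter has a parity, with $\lend$ counting as odd. There
is a map $F:\Gamma^3\to\Gamma$ such that, for all $t,k\geq0$, position
$k$ of $c_{t+1}$ holds $F(c_t[k-1,k+1])$. We choose $F$ so that it
returns the middle letter whenever its argument contains no head, no
flag \emph{last} and no letter $\rend_p$. The links are all words
$\alpha\beta$ of two letters of opposite parity such that
\begin{enumerate}[$\bullet$]
\item if $\alpha=\lend$ and $\beta$ is a square letter, then $\beta$ has
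the flag \emph{first}, and
\item if $\alpha$ is a square letter and $\beta=\rend_p$, then $\alpha$
has the flag \emph{last}.
\end{enumerate}
There are four seeds $s_0,s_1,s_2,s_3$, with values
$\lend,\rend_0,\rend_1,\rend_0$. From now on we use the table of
Section~\ref{sec-automaton} for these data.

A sequence of cells is \emph{genuine} if it spells a factor, possibly
empty, of some $c_t$. An \emph{extension} of a sequence $z$ is a
sequence $z_1\,z\,z_2$, where $z_1$ is empty or $s_0$, and $z_2$ is a
subsequence of $s_1s_2s_3$.

\begin{lemma}\label{lem-genuine}
Let $z$ be genuine. Then $z$ is a population, $z'$ is genuine, and every
linked extension of $z$ is genuine.
\end{lemma}
\begin{proof}
Neighbouring letters of $c_t$ form a link, so $z$ is linked. If $z$
spells $c_t[i,j]$ with $j\geq i+2$, then $z'$ spells $c_{t+1}[i+1,j-1]$.
Otherwise $z'$ is empty. This gives the first two claims.

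For the last claim, we add the seeds one at a time. A single seed is
genuine, so we may assume that the current sequence spells a nonempty
factor $v$ of some $c_t$. Suppose that $\lend\,v$ begins with a link.
Then either $v$ begins at position $0$ of $c_t$, or $v$ begins with
$\rend_0$, in which case $\lend\,v$ is a prefix of $c_0$. Suppose that
$v\,\rend_p$ ends with a link. Then either $v=\lend$ and $p=0$, which
gives a prefix of $c_0$, or the last letter of $v$ is $\rend_{1-p}$ or a
square letter of parity $1-p$ with the flag \emph{last}. In the latter
two cases, $v$ is followed by $\rend_p$ in $c_t$.
\end{proof}

We can now define $\rho$. Fix the end $(i_0,j_0)$ of a segment of
type~1, and let $\star$ be the word $X_{i_0}Y_{j_0}$. It can be
cancelled or used for a birth. Define
\begin{align*}
T&=X_0^{13D}\,\star\,Y_0^{13D},\\
K_s&=X_0^{3D-s-1}\,X_{i_0+1}\,\star\,Y_0^{3D-s}
   \qquad\text{for each seed }s,\\
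\rho&=K_{s_0}\;T\;K_{s_1}K_{s_2}K_{s_3}\;V_0 .
\end{align*}
The word $T$ is the layer described above. It will also be the source
word of the reachability problem. The word $K_s$ is an optional seed, in
the following sense.

\begin{lemma}\label{lem-seed}
If $\BB$ is tame, then $N_\BB(K_s)=\{\eps,\,V_{3D-s}\}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem-order}(i), we may rewrite $\star$ first. If it is
cancelled, then the remaining $3D-s$ opening letters cancel against
$Y_0^{3D-s}$, leaving $\eps$. Suppose that it is replaced by $V_0$. The
point $(i_0+1,1)$ lies on a segment of type~2, so it is in
$C\setminus E$. Hence $3D-s$ letters are cancelled at each end of $V_0$,
leaving $V_{3D-s}$. If $\star$ is replaced by another member of $\BB$,
then no final word is reachable, by Lemma~\ref{lem-table}(ii).
\end{proof}

The next two lemmas show that the final descendants of $T$ all come from
the run of the machine, and that the ones we need are present.

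\begin{lemma}\label{lem-sound}
If $T\to_\rho^*t$ and $t$ is final, then $t=\varphi(z)$ for a genuine
sequence $z$.
\end{lemma}
\begin{proof}
Let $\BB=\{\psi(z)\mid z\text{ genuine}\}$. This set is tame by
Lemma~\ref{lem-round}(iii). We have $N_\BB(\star)=\{\eps\}\cup\BB$.
Hence Lemmas~\ref{lem-order}(ii), \ref{lem-round}(ii)
and~\ref{lem-genuine} give
\begin{equation}\label{eq-layer}
N_\BB(T)\subseteq\{\varphi(z)\mid z\text{ genuine}\}.
\end{equation}
By Lemma~\ref{lem-invariant}, it suffices to prove
$N_\BB(\rho)\subseteq\BB$.

Let $r\in N_\BB(\rho)$. Apply Lemma~\ref{lem-order}(ii) to the first
five factors of $\rho$, and use~\eqref{eq-layer}, Lemma~\ref{lem-seed}
and $\varphi(z)\approx V(z)$. We find that
\[
r\in N_\BB\bigl(V(\hat z)\,V_0\bigr)
\]
for an extension $\hat z$ of a genuine sequence $z$. If two neighbouring
cells $u,v$ of $\hat z$ were not linked, then $V(\hat z)$ would contain
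$X_{3D-u+1}Y_{3D-v+1}$, and this set would be empty by
Lemma~\ref{lem-table}(iii). So $\hat z$ is linked, and hence genuine.
Lemma~\ref{lem-round}(i) now gives $r=\psi(\hat z)\in\BB$.
\end{proof}

\begin{lemma}\label{lem-complete}
We have $T\to_\rho^*\eps$. Moreover, if $z$ is genuine,
$T\to_\rho^*\varphi(z)$, and $\hat z$ is a linked extension of $z$, then
$T\to_\rho^*\varphi(\hat z')$.
\end{lemma}
\begin{proof}
Cancellations alone rewrite $T$ and each $K_s$ to $\eps$. In particular
$\rho\to_\rho^*V_0$. Hence $\to_\rho$ simulates every derivation for the
tame set $\{V_0\}$.

Write $\hat z=z_1zz_2$. We perform a birth at the factor $\star$ of $T$.
Inside the inserted copy of $\rho$, we rewrite $T$ by the given
derivation, and each $K_s$ to $\eps$ or to $V_{3D-s}$ as required. This
gives
\[
T\;\to_\rho^*\;X_0^{13D}\;V(z_1)\,\varphi(z)\,V(z_2)\;V_0\;Y_0^{13D}.
\]
For the tame set $\{V_0\}$, Lemma~\ref{lem-round}(i) yields
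$V(z_1)\varphi(z)V(z_2)V_0\approx V(\hat z)V_0\approx\psi(\hat z)$. By
Lemma~\ref{lem-round}(ii), the displayed word rewrites to
$\varphi(\hat z')$.
\end{proof}

For $e\in\mathbb N$, let $d_e$ be the word $\lend$ followed by the
square letters for positions $0,\dots,e+1$ with content $\#$ at position
$e$, blanks elsewhere, no head and no flag \emph{last}. Let $z_e$ be the
sequence of the $e+1$ three-letter factors of $d_e$. On each of these,
$F$ returns the middle letter. So $z_e$ and all its successors spell
factors of $d_e$, and $z_e$ is a population, whether or not $e\in H$.
Therefore $\varphi(z_e)$ is defined and computable from $e$.

\begin{lemma}\label{lem-reduction}
$T\to_\rho^*\varphi(z_e)$ if and only if $e\in H$.
\end{lemma}
\begin{proof}
$\Rightarrow$: By Lemma~\ref{lem-sound}, $\varphi(z_e)=\varphi(z)$ for a
genuine $z$. By Lemma~\ref{lem-round}(iii), the sequences $z$ and $z_e$
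have the same length, the same first cell and the same last cell. So
some $c_t$ has a factor of length $e+1$ whose first letter has the flag
\emph{first} and whose last letter has content $\#$. Thus the machine
writes $\#$ on square $e$, and $e\in H$.

$\Leftarrow$: Call $c_t[0,k]$ \emph{attained} if
$T\to_\rho^*\varphi(z)$ for some $z$ that spells it. We apply
Lemma~\ref{lem-complete} repeatedly. The extension $s_0s_1s_2$ of the
empty sequence spells $c_0[-1,1]$, so $c_1[0,0]$ is attained. Suppose
that $c_t[0,t-1]$ is attained. Adding $s_0$ on the left, and $s_1s_2$ or
$s_2s_3$ on the right according to the parity of $t$, gives a sequence
that spells $c_t[-1,t+1]$. So $c_{t+1}[0,t]$ is attained. Similarly,
adding only $s_0$ leads from $c_t[0,k]$ to $c_{t+1}[0,k-1]$ for
$k\geq1$. It follows that $c_t[0,k]$ is attained whenever $0\leq k<t$
and $t+k$ is odd.

Now let $e\in H$. By the choice of the machine, there are arbitrarily
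large $t$ such that both $c_t$ and $c_{t+1}$ begin with $d_e$. So we can
choose $t$ such that $c_t[-1,e+1]=d_e$ and $c_t[0,e+1]$ is attained.
Adding $s_0$ once more gives a sequence that spells $d_e$. Its successor
is $z_e$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm-main}
There are words $R,w_0\in\{a,b\}^*$ such that, for the two-rule system
\[
S_R=\{\;aabb\to\eps,\quad (aab)^2a^4(abb)^4b^2\to R\;\},
\]
both $\{t\mid w_0\to_{S_R}^*t\}$ and $\{w\mid w\to_{S_R}^*\eps\}$ are
complete r.e.\ sets. In particular, both are undecidable.
\end{thm}
\begin{proof}
Carry out the construction above for a complete r.e.\ set $H$. Enlarge
the table by opening letters $X'_0,\dots,X'_n$ and closing letters
$Y'_0,\dots,Y'_n$. Add to $C$ exactly the pairs $(X'_i,Y_i)$ and
$(X_i,Y'_i)$, and leave $I$ and $J$ unchanged. The new letters do not
occur in $T$ or $\rho$, so derivations from $T$ are not affected. Apply
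Theorem~\ref{thm-encoding} to the enlarged bracket system, and put
$R=\enc(\rho)$ and $w_0=\enc(T)$. By Lemma~\ref{lem-reduction},
\[
e\in H\quad\Longleftrightarrow\quad w_0\to_{S_R}^*\enc(\varphi(z_e)).
\]
So the first set is complete.

For the second set, write
$\varphi(z_e)=Y_{j_1}\cdots Y_{j_k}\,X_{i_l}\cdots X_{i_1}$, and put
\[
A_e=X'_{j_k}\cdots X'_{j_1},\qquad B_e=Y'_{i_1}\cdots Y'_{i_l}.
\]
By Lemma~\ref{lem-order}(ii), $A_eTB_e\to_\rho^*\eps$ holds iff
$A_evB_e\to_\rho^*\eps$ for some $v\in N_\rho(T)$. Two primed letters
never cancel each other. So the latter holds iff $A_e$ cancels exactly
the closing letters of $v$ and $B_e$ cancels exactly its opening
letters, that is, iff $v=\varphi(z_e)$. Since $\eps$ is final,
Theorem~\ref{thm-encoding} and Lemma~\ref{lem-reduction} give
\[
e\in H\quad\Longleftrightarrow\quad \enc(A_eTB_e)\to_{S_R}^*\eps .
\qedhere
\]
\end{proof}

Together with Lemma~\ref{lem-one}, this determines the boundary.

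\begin{cor}
Reachability for SRS with at most $k$ rules is decidable if and only if
$k\leq1$.\qed
\end{cor}

\noindent
\emph{Remark:}
The empty right-hand side is not essential. We use a standard coding
(see~\cite{NB}). Let $\theta$ be the morphism with $\theta(a)=dc$ and
$\theta(b)=ddc$, and replace each rule $l\to r$ by
$c\,\theta(l)\to c\,\theta(r)$. The occurrences of $c\,\theta(l)$ in
$c\,\theta(w)$ correspond exactly to the occurrences of $l$ in $w$.
Hence reachability is also undecidable for a fixed two-rule system over
two letters in which all four sides are nonempty.

\section{Conclusions}

\noindent
Two string rewrite rules suffice for undecidable reachability, and one
does not. The first rule can be taken to be $aabb\to\eps$, the second
left-hand side has $24$ letters, and the simulated machine enters only
through the second right-hand side. Either the source or the target can
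be fixed.

We have made no attempt to keep that right-hand side short. Our system
is not terminating, which is unavoidable because reachability is
decidable for finite terminating systems. It is not confluent either,
since $L$ has the two normal forms $\eps$ and $\enc(V_0)$. We do not
know whether reachability can be undecidable for a confluent system with
two rules. Finally, the construction depends on one rule erasing what
the other inserts, so it does not settle the termination problem for a
single string rule~\cite{RTA,Kfoury}.

\end{document}
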